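# An $n^{1/4+\varepsilon}$-approximation for positive semidefinite $k$-Dense-Subgraph and sparse PCA

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\varepsilon>0$ we give deterministic polynomial-time $O(n^{1/4+\varepsilon})$-approximation algorithms for two problems on an arbitrary positive semidefinite $n\times n$ matrix: $k$-Dense-Subgraph with weights of arbitrary sign, and sparse PCA. For the first problem, d'Aspremont and El Karoui obtained the ratio $O(n/k)$. For the second, Chan, Papailiopoulos and Rubinstein obtained $n^{1/3}$ and asked for an improvement. Under the bipartite planted clique conjecture, the exponent $1/4$ is optimal for both problems.

## 1. Introduction

Let $M$ be a rational positive semidefinite (PSD) $n\times n$ matrix, and let $1\le k\le n$. Write $\|v\|_0$ for the number of nonzero entries of $v$. Define

$$
\begin{aligned}
\mathcal D_k(M)&=\max\{v^TMv:\ v\in\{0,1\}^n,\ \|v\|_0\le k\},\\
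\mathcal S_k(M)&=\max\{v^TMv:\ v\in\{0,\pm1\}^n,\ \|v\|_0\le k\},\\
\lambda_k(M)&=\max\{v^TMv/\|v\|^2:\ 1\le\|v\|_0\le k\}.
\end{aligned}
$$

The first is PSD $k$-Dense-Subgraph and the third is sparse PCA. The second is the central quantity of d'Aspremont and El Karoui [1]: if $F$ is a basis of the nullspace of a coding matrix, the constant $\sigma_k(F)^2$ in their weak recovery condition equals $\mathcal S_k(FF^T)$. An *$\alpha$-approximation* returns a feasible vector whose value is at least $1/\alpha$ times the optimum.

### Previous results

* D'Aspremont and El Karoui [1, Proposition 4.1] showed that a semidefinite relaxation approximates $\mathcal D_k(M)$ within $(2\pi+o(1))\,n/k$ when $k\ge n^{1/3}$.
* Chan, Papailiopoulos and Rubinstein [2] gave a $\min\{\sqrt k,\,n/k\}$-approximation for sparse PCA. Its worst-case ratio is $n^{1/3}$. To our knowledge, this exponent has not been improved for general inputs. Through Lemma 9 below it also gives $\widetilde O(n^{1/3})$ for $\mathcal D_k$ and $\mathcal S_k$, so $1/3$ is the exponent to beat for all three problems.
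* Bhaskara, Charikar, Chlamtáč, Feige and Vijayaraghavan [3] achieved $O(n^{1/4+\varepsilon})$ for densest $k$-subgraph in graphs, where the weights are nonnegative. It is asked in [2, §1.1] whether similar ideas can improve the guarantee for sparse PCA.

Related work includes certificates for sparse singular values of *random* matrices [4] and worst-case approximations of $2\to q$ norms [5].

### New results

**Theorem 1.** For every fixed $\varepsilon>0$, sparse PCA has a deterministic polynomial-time $O_\varepsilon(n^{1/4+\varepsilon})$-approximation, for all PSD matrices and all $k$.

**Theorem 2.** The same holds for $\mathcal D_k$ and $\mathcal S_k$.

**Theorem 3.** Assume the bipartite planted clique conjecture, stated in Section 7. For every fixed $\varepsilon\in(0,1/4)$, none of the three problems has a polynomial-time $n^{1/4-\varepsilon}$-approximation.

Theorems 1 and 2 improve on $\min\{\sqrt k,n/k\}$ by a polynomial factor whenever $k=n^a$ with $1/2<a<3/4$. This is the whole range in which that ratio exceeds $n^{1/4}$.

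For the setting of [1], Theorem 2 computes a number $\bar\sigma$ with
$$\sigma_k(F)\le\bar\sigma\le O_\varepsilon(n^{1/8+\varepsilon})\,\sigma_k(F)$$
for every $F$ and $k$. The guarantee in [1] is $O(\sqrt{n/k})$.

The exponent of the running time grows very quickly with $1/\varepsilon$, so the algorithms are not practical.

### Idea of the proof

The algorithm lists polynomially many supports and tests each one. Suppose they all have value at most $1$, while the optimum exceeds $\lambda\approx n^{1/4+\varepsilon}$. Write $M=AA^T$, let $x$ be an optimal direction, and put $y=Ax$.

We show first that no tensor we compute can correlate strongly with a tensor power of $x$. We then construct one that does. The construction maintains lists of polynomials, with small coefficients, that dominate the linear form $\langle x^{\otimes t},\cdot\rangle$ at *every* point. Domination at every point is preserved by linear maps and by composition, whatever the signs in $M$.

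We pass such lists around the cycle
$$x\ \longrightarrow\ (y_i^2)_i\ \longrightarrow\ \sum_i y_i^2a_ia_i^T\ \succeq\ \frac{\lambda^2}{k}\,xx^T ,$$
where the $a_i^T$ are the rows of $A$. The first arrow scales the coefficients by about $\sqrt n/k$, and the last inequality scales them by $k/\lambda^2$. Each round therefore gains a polynomial factor when $\lambda^2\gg\sqrt n$.

Some ingredients have precedents. Bounding norms by polynomials appears in [6], and the fourth-moment matrix is a standard tool [7]. The partition in Lemma 7 is in the spirit of density-restoring partitions [8]. No result from these papers is used.

**Notation.** For vectors and tensors, $\|\cdot\|$ is the Euclidean norm. For matrices we write $\|\cdot\|_{\rm op}$ and $\|\cdot\|_F$. The entrywise product is $\circ$, and $M_T$ is a principal submatrix. We identify matrices with tensors of order two and reorder tensor factors when convenient. A zeroth tensor power is the scalar $1$.

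## 2. The core procedure

Fix an integer $q\ge1$, and let $n\ge2$. Set
$$
w=2\lceil n^{1/q^2}\rceil,\quad z=w^q,\quad \ell=z\lceil n^{1/8}\rceil,\quad \lambda=\ell^2,
$$
$$
D=\lceil n/k\rceil,\quad \beta=\lambda^2/k,\quad \gamma=\beta/z^3 .
$$
Then $z\ge w\ge4$, $z\ge n^{1/q}$, and $\lambda=O_q(n^{1/4+2/q})$. Since $n\le\lambda^4/z^8$, we have $D\le 2n/k\le2\beta\lambda^2/z^8$. It follows that
$$
4D/k\le\gamma^2,\qquad 3z^2D/\lambda\le\gamma\lambda. \tag{1}
$$

Let $V=\mathbb R^n$. Let $A$ be a rational $n\times n$ matrix with rows $a_1^T,\dots,a_n^T$, and put $M=AA^T$.

To **test** a set $T$ with $|T|\le k$ is to check whether $M_T\preceq I$, or equivalently whether $\sum_{i\in T}a_ia_i^T\preceq I$. Symmetric Gaussian elimination does this in polynomial time. If the test fails, it returns a rational vector $v$ supported on $T$ with $v^TMv>\|v\|^2$.

**Proposition 4.** For fixed $q$ there is a deterministic polynomial-time procedure that, given $A$ and $k$, performs a sequence of tests. If $\lambda_k(AA^T)\ge\lambda$, one of the tests fails.

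We describe the procedure in the course of the proof, which ends in Section 5. It stops at the first failed test. For the analysis, **assume that $\lambda_k(M)\ge\lambda$ and that every test passes**. We derive a contradiction.

First partition $[n]$ into $D$ sets of size at most $k$, and test each. This gives
$$
\|a_i\|\le1,\qquad \|A\|_{\rm op}^2\le D. \tag{2}
$$
Hence $\lambda\le D$. (If $\lambda>D$, the procedure stops here.) Together with (1), this gives
$$
\ell\le n,\qquad z^2/\ell\le\gamma\ell. \tag{3}
$$

Choose $S$ with $|S|\le k$ such that $\Sigma=\sum_{i\in S}a_ia_i^T$ has largest eigenvalue $\lambda_*\ge\lambda$. Let $x$ be a corresponding unit eigenvector, and let $y=Ax$. The procedure does not know $S$, $x$ or $y$. We call an object **explicit** if the procedure computes it. Explicit objects will always be rational.

For a tuple $\mathbf i=(i_1,\dots,i_t)$, write $a_{\mathbf i}=a_{i_1}\otimes\dots\otimes a_{i_t}$ and $y_{\mathbf i}=y_{i_1}\cdots y_{i_t}$.

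To **probe** an explicit vector $f\in V$ is to test a set of $k$ indices with the largest values of $|\langle a_i,f\rangle|$. After the probe we know that
$$
\sum_{i\in T}\langle a_i,f\rangle^2\le\|f\|^2\qquad\text{for every }T\text{ with }|T|\le k. \tag{4}
$$

**Lemma 5.** For an explicit $\Theta\in V^{\otimes s}$, at most $sn^{s-1}$ tests guarantee that
$$|\langle\Theta,x^{\otimes s}\rangle|\le\ell^{-s}\|\Theta\|.$$

*Proof.* A fiber of a tensor in position $j$ is a vector obtained by fixing all indices except the $j$th. For each $j\le s$, probe every fiber in position $j$ of $(A^{\otimes(j-1)}\otimes I)\Theta$.

Let $A_S$ be $A$ with the rows outside $S$ set to zero. Each fiber in position $j$ of $(A_S^{\otimes(j-1)}\otimes I)\Theta$ is either zero or has been probed. Summing (4), with $T=S$, over these fibers gives
$$\|(A_S^{\otimes j}\otimes I)\Theta\|\le\|(A_S^{\otimes(j-1)}\otimes I)\Theta\|.$$
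Thus $\|A_S^{\otimes s}\Theta\|\le\|\Theta\|$. Since $A_S^TA_S=\Sigma\succeq\lambda xx^T$,
$$\lambda^s\langle\Theta,x^{\otimes s}\rangle^2\le\langle\Theta,\Sigma^{\otimes s}\Theta\rangle\le\|\Theta\|^2.\qquad\square$$

Whenever we invoke Lemma 5, the procedure performs the corresponding tests.

**Lemma 6.** The matrix $B=\sum_{i=1}^n y_i^2a_ia_i^T$ satisfies $B\succeq\beta xx^T$. Moreover, there are explicit matrices $R$ and $N$ such that, as a vector in $V\otimes V$,
$$
B=R(y\circ y)+b,\qquad \|R\|_{\rm op}\le2,\qquad bb^T\preceq N,\qquad \|N\|_F\le(\gamma\lambda)^2 .
$$

*Proof.* We have $\lambda_*x=\sum_{i\in S}y_ia_i$. By Cauchy–Schwarz, every $\xi\in V$ satisfies
$$\lambda^2\langle x,\xi\rangle^2\le k\sum_{i\in S}y_i^2\langle a_i,\xi\rangle^2\le k\,\xi^TB\xi .$$
This proves the first claim.

Let $\Phi$ be the matrix with columns $a_i\otimes a_i$, and let $K=\Phi^T\Phi=M\circ M$. Probe every $a_j$. By (2) and (4), any $k$ entries in a row of $K$ sum to at most $1$. So in each row fewer than $k$ entries exceed $1/k$, and these entries sum to at most $1$.

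Write $K=K_1+K_0$, where $K_1$ contains the entries exceeding $1/k$. The matrix $K_1$ is symmetric and nonnegative, with row sums at most $1$, so $\|K_1\|_{\rm op}\le1$. Also $\|K_0\|_F\le n/k\le D$. By Weyl's inequality, the eigenvalues $\mu_j\ge0$ of $K$ satisfy
$$\sum_j(\mu_j-1)_+^2\le D^2 .$$

Put $\varphi(\mu)=1/(1+(\mu/4)^n)$, and define the rational matrices
$$R=\Phi\,\varphi(K),\qquad H=\Phi\,(I-\varphi(K))\,\Phi^T\succeq0 .$$
Then $\|R\|_{\rm op}^2=\max_j\mu_j\varphi(\mu_j)^2\le4$. The nonzero eigenvalues of $H$ are the nonzero numbers $\mu_j(1-\varphi(\mu_j))$. Such a number is at most $2^{1-n}$ if $\mu_j\le2$, and at most $2(\mu_j-1)$ otherwise. Hence
$$\|H\|_F\le2^{1-n}\sqrt n+2D\le3D .$$

Since $B=\Phi(y\circ y)$ and $y\circ y=\Phi^Tx^{\otimes2}$, the decomposition holds with $b=Hx^{\otimes2}$. Cauchy–Schwarz, followed by Lemma 5 for $H\in V^{\otimes4}$, gives
$$bb^T\preceq\langle H,x^{\otimes4}\rangle\,H\preceq3D\lambda^{-2}H=:N .$$
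Finally, $\|N\|_F\le(3D/\lambda)^2\le(\gamma\lambda)^2$ by (1). $\square$

## 3. Covers

Let $\mathcal H$ be a Euclidean space and let $v\in\mathcal H$. Consider a finite list $\mathcal P$ of tensors $P\in\mathcal H^{\otimes m}$, where the *degree* $m\ge1$ may depend on $P$. The list **covers** $v$ if, for every $\xi\in\mathcal H$, some $P\in\mathcal P$ satisfies
$$|\langle v,\xi\rangle|^m\le|\langle P,\xi^{\otimes m}\rangle| .$$
The **cost** of the list is $\max_{P\in\mathcal P}\|P\|^{1/m}$. Below, "of cost $c$" means of cost at most $c$.

We use four rules.

**(C1) Linear images.** If $\mathcal P$ covers $v$ and $\Lambda$ is linear, then $\{\Lambda^{\otimes m}P:P\in\mathcal P\}$ covers $\Lambda v$. The cost is multiplied by at most $\|\Lambda\|_{\rm op}$. To see this, apply the definition to $\Lambda^T\xi$.

**(C2) Composition.** Suppose $\mathcal P$ covers $v$. Suppose each $P\in\mathcal P$, viewed as a vector of $\mathcal H^{\otimes m}$, has a cover $\mathcal Q_P$ of cost $c^m$. Then $\bigcup_P\mathcal Q_P$ is a cover of $v$ of cost $c$. Indeed, given $\xi$, choose $P$ for $\xi$, and then choose $Q\in\mathcal Q_P$, of degree $m'$, for $\xi^{\otimes m}$. We get
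$$|\langle v,\xi\rangle|^{mm'}\le|\langle Q,\xi^{\otimes mm'}\rangle|,\qquad \|Q\|\le c^{mm'} .$$

**(C3) Sums.** If $v_1,\dots,v_J$ have covers of cost $c$, their sum has a cover of cost $Jc$. Take the union of the covers of the vectors $Jv_j$, and use $|\langle\sum_jv_j,\xi\rangle|\le\max_j|\langle Jv_j,\xi\rangle|$.

**(C4) Quadratic domination.** If $vv^T\preceq Z$, then $\{Z\}$ covers $v$, with degree $2$ and cost $\|Z\|_F^{1/2}$.

Intermediate covers and linear maps may depend on the unknown $x$. In (C2), the resulting cover is explicit as long as the lists $\mathcal Q_P$ are explicit.

We will maintain two routines.

> An **$X(c)$-routine** takes $t$ and outputs an explicit cover of $x^{\otimes t}\in V^{\otimes t}$ of cost $c^t$.
>
> A **$Y(\kappa)$-routine** takes $t$, a rational PSD matrix $\rho$ on $V^{\otimes t}$ with $\operatorname{tr}\rho\le1$, and a rational vector $h\in\mathbb R^{[n]^t}$ satisfying
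> $$h_{\mathbf i}^2\le a_{\mathbf i}^T\rho\,a_{\mathbf i}\quad\text{for all }\mathbf i .$$
> It outputs an explicit cover of $h\circ y^{\otimes t}$ of cost $\kappa^t$.

Both routines may perform tests. The case $t=0$ is trivial, because an explicit scalar covers itself. By rescaling, a $Y(\kappa)$-routine also handles $\operatorname{tr}\rho\le\tau^2$ for any given rational $\tau>0$, with cost $\tau\kappa^t$.

There is an $X(n)$-routine: by (C4), $\{I\}$ covers $x^{\otimes t}$ with cost $n^{t/4}$.

There is also a $Y(n)$-routine. By (2), $|h_{\mathbf i}|\le1$ and $\|y\|^2\le n$. So $\{n^tI\}$ covers $h\circ y^{\otimes t}$ with cost $n^{3t/4}$.

## 4. Improving the routines

**Lemma 7.** Suppose we have an $X(c)$-routine and a $Y(\kappa)$-routine, with $c\ge\ell$ and $\kappa\ge z\gamma c$. Then we can construct a $Y(2\kappa/w)$-routine.

*Proof.* Let $(t,\rho,h)$ be an input, with $t\ge1$. For $E\subseteq[t]$ and $\mathbf i\in[n]^E$, contract $\rho$ in the positions of $E$:
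$$\rho^{\mathbf i}=(a_{\mathbf i}^T\otimes I)\,\rho\,(a_{\mathbf i}\otimes I).$$
This is a PSD matrix on the remaining tensor factors. Call $\mathbf i$ **light** if $\operatorname{tr}\rho^{\mathbf i}\le k^{-|E|}$. The empty tuple is light.

Assign to each tuple in $[n]^t$ an inclusion-maximal set $E$ on which its restriction is light. Let $h^E$ agree with $h$ on the tuples assigned to $E$ and vanish elsewhere. Then
$$h\circ y^{\otimes t}=\sum_{E\subseteq[t]}v_E,\qquad v_E=h^E\circ y^{\otimes t}.$$
By (C3), it suffices to give each $v_E$ an explicit cover of cost $(\kappa/w)^t$.

Fix $E$, and put $U=[t]\setminus E$, $e=|E|$ and $u=|U|$. Index entries by $(\mathbf i,\mathbf j)\in[n]^E\times[n]^U$. Then $h^E(\mathbf i,\mathbf j)=0$ unless $\mathbf i$ is light, and
$$
h^E(\mathbf i,\mathbf j)^2\le a_{\mathbf j}^T\rho^{\mathbf i}a_{\mathbf j}. \tag{5}
$$

**Case 1: $e\ge t/q$.** Let $\mathcal P$ be the cover of $x^{\otimes e}$ produced by the $X(c)$-routine. The vector $v_E$ is the image of $x^{\otimes e}$ under the linear map
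$$\zeta\longmapsto h^E\circ(A^{\otimes e}\zeta\otimes y^{\otimes u}).$$
By (C1), $v_E$ is covered by tensors $\widetilde P$, one for each $P\in\mathcal P$.

Fix $P$, of degree $m$, and put $\psi=A^{\otimes em}P$. For $\mathbf I=(\mathbf i^1,\dots,\mathbf i^m)$ and $\mathbf J=(\mathbf j^1,\dots,\mathbf j^m)$, the entries of $\widetilde P$ are
$$
\widetilde P(\mathbf I,\mathbf J)=G(\mathbf I,\mathbf J)\,y_{\mathbf J},
\qquad
G(\mathbf I,\mathbf J)=\psi_{\mathbf I}\prod_{r=1}^mh^E(\mathbf i^r,\mathbf j^r).
$$
The array $G$ is explicit. So is the PSD matrix
$$
\rho'=4\sum_{\mathbf I:\ \text{all }\mathbf i^r\text{ light}}\psi_{\mathbf I}^2\ \rho^{\mathbf i^1}\otimes\dots\otimes\rho^{\mathbf i^m}
$$
on $V^{\otimes um}$. By (2), $\|\psi\|^2\le(Dc^2)^{em}$. Lightness, (1) and $em\ge1$ then give
$$\operatorname{tr}\rho'\le4(Dc^2/k)^{em}\le(\gamma c)^{2em}.$$

Choose rational numbers $h'_{\mathbf J}$ with
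$$\|G(\cdot,\mathbf J)\|\le h'_{\mathbf J}\le2\|G(\cdot,\mathbf J)\| .$$
By (5), $(h'_{\mathbf J})^2\le a_{\mathbf J}^T\rho'a_{\mathbf J}$. The $Y(\kappa)$-routine therefore gives an explicit cover of $h'\circ y^{\otimes um}$ of cost $(\gamma c)^{em}\kappa^{um}$.

Now $\widetilde P$ is the image of $h'\circ y^{\otimes um}$ under the explicit linear map defined on basis vectors by
$$\mathbf e_{\mathbf J}\longmapsto G(\cdot,\mathbf J)\otimes\mathbf e_{\mathbf J}/h'_{\mathbf J},$$
with value zero when $h'_{\mathbf J}=0$. The columns of this map are orthogonal and have norm at most $1$, so it is a contraction. By (C1), $\widetilde P$ has an explicit cover of cost $((\gamma c)^e\kappa^u)^m$. By (C2), $v_E$ has an explicit cover of cost
$$(\gamma c)^e\kappa^u\le\kappa^tz^{-e}\le(\kappa/w)^t .$$

**Case 2: $e<t/q$.** Split $v_E$ according to the value of $\mathbf i$. There are at most $n^e$ nonzero pieces. Each has the form $\mathbf e_{\mathbf i}\otimes(g\circ y^{\otimes u})$, where $\mathbf i$ is light and $g=h^E(\mathbf i,\cdot)$. Fix one such piece.

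For $r\in U$, let $\rho_r$ be the partial trace of $\rho^{\mathbf i}$ over all positions other than $r$. Then $\operatorname{tr}\rho_r\le k^{-e}$. Put
$$T_r=\{j\in[n]:\ a_j^T\rho_ra_j>k^{-e-1}\}.$$
If $j\notin T_r$, then extending $\mathbf i$ by $j$ in position $r$ gives a light tuple. By maximality of $E$, the vector $g$ is therefore supported on $\prod_{r\in U}T_r$.

If $|T_r|\ge k$, test a $k$-element subset $T$ of $T_r$. This test cannot pass, since passing would give
$$k^{-e}<\sum_{j\in T}a_j^T\rho_ra_j\le\operatorname{tr}\rho_r\le k^{-e}.$$
So $|T_r|<k$ for every $r$, and we test each $T_r$. By (5),
$$
\|g\|^2\le\operatorname{tr}\Big(\rho^{\mathbf i}\bigotimes_{r\in U}\sum_{j\in T_r}a_ja_j^T\Big)\le\operatorname{tr}\rho^{\mathbf i}\le1 .
$$

Let $|g|$ be the entrywise absolute value of $g$, and consider the explicit tensor $\Theta=\sum_{\mathbf j}|g_{\mathbf j}|\,a_{\mathbf j}\otimes a_{\mathbf j}$. The matrix $M_{T_r}\circ M_{T_r}$ is a principal submatrix of $M_{T_r}\otimes M_{T_r}$, so its operator norm is at most $1$. Hence
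$$\|\Theta\|^2=|g|^T\Big(\bigotimes_{r\in U}(M_{T_r}\circ M_{T_r})\Big)|g|\le1 .$$
Lemma 5 gives
$$\sum_{\mathbf j}|g_{\mathbf j}|\,y_{\mathbf j}^2=\langle\Theta,x^{\otimes2u}\rangle\le\ell^{-2u}.$$
By Cauchy–Schwarz, every $\xi$ satisfies
$$\langle g\circ y^{\otimes u},\xi\rangle^2\le\ell^{-2u}\sum_{\mathbf j}|g_{\mathbf j}|\,\xi_{\mathbf j}^2 .$$
By (C4), the explicit matrix $\ell^{-2u}\operatorname{diag}|g|$ covers $g\circ y^{\otimes u}$ with cost $\ell^{-u}$.

By (C1) and (C3), $v_E$ has an explicit cover of cost $n^e\ell^{-u}$. Using (3), $e<t/q$ and $n^{1/q}\le z$, we get
$$n^e\ell^{-u}=(n\ell)^e\ell^{-t}\le(z^2/\ell)^t\le(\gamma\ell)^t\le(\gamma c)^t\le(\kappa/w)^t .\qquad\square$$

**Lemma 8.** Suppose we have an $X(c)$-routine and a $Y(\kappa)$-routine, with $c\ge\ell$ and $\kappa\le z\gamma c$. Then we can construct an $X(2c/w)$-routine.

*Proof.* We first cover tensor powers of $y\circ y$. For any $s$,
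$$(y\circ y)^{\otimes s}=(A^{\otimes s}x^{\otimes s})\circ y^{\otimes s}.$$
By (C1), this vector is covered by the tensors $(A^{\otimes sm}P)\circ y^{\otimes sm}$, where $P$ ranges over the cover of $x^{\otimes s}$ from the $X(c)$-routine and $m$ is the degree of $P$.

For each $P$, apply the $Y(\kappa)$-routine with $\rho=PP^T$ and $h=A^{\otimes sm}P$. Here $h_{\mathbf i}^2=a_{\mathbf i}^T\rho\,a_{\mathbf i}$ and $\operatorname{tr}\rho\le c^{2sm}$. By (C2), $(y\circ y)^{\otimes s}$ has an explicit cover of cost $(c\kappa)^s$.

Put $\theta=2z\gamma c^2$. Using Lemma 6, write $B=b_0+b$ with $b_0=R(y\circ y)$. By (C1), $b_0^{\otimes s}$ has an explicit cover of cost $(2c\kappa)^s\le\theta^s$. Since $c^2\ge\lambda$, we also have $\|N\|_F\le\theta^2$.

Expand $B^{\otimes t}$ into $2^t$ terms. Up to reordering of factors, each term is $b^{\otimes e}\otimes b_0^{\otimes u}$ with $e+u=t$. Since $bb^T\preceq N$, rule (C4) shows that this term is covered by the single tensor
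$$N^{\otimes e}\otimes b_0^{\otimes2u},$$
of degree $2$. This tensor is the image of $b_0^{\otimes2u}$ under the explicit map $\zeta\mapsto N^{\otimes e}\otimes\zeta$, whose norm is at most $\theta^{2e}$. So it has an explicit cover of cost $\theta^{2t}$. By (C2), the term has an explicit cover of cost $\theta^t$. By (C3), $B^{\otimes t}$ has one of cost $(2\theta)^t$.

Finally, $B\succeq\beta xx^T$, so $\{\beta^{-t}B^{\otimes t}\}$ covers $x^{\otimes t}$ with degree $2$. Applying (C2) once more gives an explicit cover of $x^{\otimes t}$ of cost
$$(2\theta/\beta)^{t/2}=(2c/z)^t\le(2c/w)^t .\qquad\square$$

## 5. Proofs of Proposition 4 and Theorem 1

*Proof of Proposition 4.* Start with $c=\kappa=n$. While $c\ge\ell$, apply Lemma 7 if $\kappa\ge z\gamma c$, and Lemma 8 otherwise. Each step multiplies one of $c,\kappa$ by $2/w\le n^{-1/q^2}$.

Lemma 8 is applied only when $c>1$, so it is applied at most $q^2$ times. By (3), Lemma 7 is applied only when $\kappa\ge\gamma\ell>1/n$, so it is applied at most $2q^2$ times. After at most $3q^2$ steps we therefore have an $X(c)$-routine with $c<\ell$.

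Run this routine with $t=1$, and apply Lemma 5 to every tensor it outputs. Take $\xi=x$ in the definition of a cover. Some output tensor $P$, of degree $m$, then satisfies
$$1\le|\langle P,x^{\otimes m}\rangle|\le\ell^{-m}\|P\|\le(c/\ell)^m<1 .$$
This is the desired contradiction.

It remains to bound the running time. The initial routines output tensors of degree $2$. Suppose the current routines output degrees at most $m$, for every $t$. Then the new routine outputs degrees at most $4m^2$. On an input of order $t$, it calls the current routines only at orders at most $2tm$. There are at most $3q^2$ steps and the final call has $t=1$, so all tensor orders are bounded in terms of $q$ alone.

For fixed $t$, each new routine does the following:

1. It makes a bounded number of calls to the current $X$-routine.
2. It makes one call to the current $Y$-routine for each tensor returned.
3. It performs polynomial-time rational computations and tests on its input and on the returned tensors.

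By induction on the number of steps, each routine runs in time polynomial in the bit length of $A$ and of its own input. The parameters and the matrices $R$ and $N$ are also computable in polynomial time. These time bounds do not use the assumption $\lambda_k(M)\ge\lambda$. $\square$

*Proof of Theorem 1.* Assume $M\ne0$ and $n\ge2$, and take $q\ge2/\varepsilon$. Symmetric Gaussian elimination gives a rational decomposition $M=\sum_{j=1}^nd_jv_jv_j^T$ with $d_j\ge0$. Choose rationals $r_j$ with $d_j\le r_j^2\le4d_j$, and let $A_0$ have columns $r_jv_j$. Then $M'=A_0A_0^T$ satisfies $M\preceq M'\preceq4M$.

Let $\mu=\max_iM'_{ii}$, so that $\mu\le\lambda_k(M')\le n\mu$. Run the procedure on $2^{-j}A_0$ for every integer $j$ with $\mu/(4\lambda)\le4^j\le n\mu$. One of these integers satisfies
$$4^j\le\lambda_k(M')/\lambda<4^{j+1},$$
and for it a test fails by Proposition 4.

Return the vector $v$ obtained from the largest $j$ for which a test fails. Then
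$$\frac{v^TMv}{\|v\|^2}\ge\frac{v^TM'v}{4\|v\|^2}\ge\frac{\lambda_k(M')}{16\lambda}\ge\frac{\lambda_k(M)}{16\lambda}.$$
Since $\lambda=O_\varepsilon(n^{1/4+\varepsilon})$, the theorem follows. $\square$

## 6. From sparse PCA to $k$-Dense-Subgraph

Theorem 2 follows from Theorem 1, applied with $\varepsilon/2$, and the next lemma.

**Lemma 9.** Let $L=1+\log_2k$. A deterministic polynomial-time $\alpha$-approximation for $\lambda_k$ on $n\times n$ PSD matrices gives such an approximation with ratio $4\alpha L^3$ for $\mathcal S_k$, and with ratio $16\alpha L^3$ for $\mathcal D_k$.

*Proof.* Write $|v|_M=\sqrt{v^TMv}$. This is a seminorm.

*Rounding.* Let $v$ have $p\le k$ nonzero entries, with magnitudes $v_1^*\ge\dots\ge v_p^*>v_{p+1}^*=0$. Let $s^{(j)}$ be the sign vector of its $j$ largest entries, and put $\omega=\max_j|s^{(j)}|_M/\sqrt j$. Since $v=\sum_j(v_j^*-v_{j+1}^*)s^{(j)}$,
$$
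|v|_M\le\omega\sum_jv_j^*(\sqrt j-\sqrt{j-1})\le\omega\|v\|\Big(\sum_{j\le k}\frac1j\Big)^{1/2}\le\omega\sqrt L\,\|v\| .
$$
So one of the sign vectors $s^{(j)}$ has Rayleigh quotient at least $1/L$ times that of $v$.

*Peeling.* Start with $Q_1=[n]$. At step $j$, apply the sparse PCA algorithm to $M_{Q_j}$, padded with zeros. Discard the coordinates outside $Q_j$ and round as above. If $M_{Q_j}=0$, take any single coordinate of $Q_j$ instead. This gives a sign vector $s_j$ with nonempty support $T_j\subseteq Q_j$ such that $|T_j|\le k$ and
$$\frac{|s_j|_M^2}{|T_j|}\ge\frac{\lambda_k(M_{Q_j})}{\alpha L}.$$
Set $Q_{j+1}=Q_j\setminus T_j$. Stop at the first $J$ with $\sum_{j\le J}|T_j|\ge k$, and put $W=\sum_{j\le J}|s_j|_M^2$.

Renumber the coordinates in order of removal, with the unremoved ones last. Fix $p\le k$. Each coordinate $p'\le p$ belongs to some $T_j$ with $Q_j\supseteq\{p,\dots,n\}$. Summing the last display over $p'\le p$ gives
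$$
p\,\lambda_k(M_{\{p,\dots,n\}})\le\alpha LW. \tag{6}
$$

Split an optimal vector for $\mathcal S_k$ into the blocks of coordinates $[p,2p)$, where $p$ runs over the powers of two that are at most $k$. Let the last block consist of all coordinates from its $p$ to $n$. There are at most $L$ blocks, and the block starting at $p$ contains at most $2p$ nonzero entries. By (6), each block has squared seminorm at most $2\alpha LW$. The triangle inequality gives
$$\mathcal S_k(M)\le2\alpha L^3W .$$

*Output.* Choose signs one at a time, keeping each new cross term nonnegative, so that
$$\Big|\sum_{j<J}\pm s_j\Big|_M^2\ge\sum_{j<J}|s_j|_M^2 .$$
Both this sum and $s_J$ are feasible for $\mathcal S_k$. The better of the two, call it $s$, has value at least $W/2\ge\mathcal S_k(M)/(4\alpha L^3)$.

Finally, write $s=s_+-s_-$ with $s_\pm\in\{0,1\}^n$ disjointly supported. One of $s_\pm$ has value at least $|s|_M^2/4$. Since $\mathcal D_k\le\mathcal S_k$, this proves the second claim. $\square$

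## 7. Optimality of the exponent

The **bipartite planted clique conjecture** (see Brennan and Bresler [9, §2]) concerns two distributions on matrices $A\in\{\pm1\}^{n\times d}$. In the null distribution, the entries are independent and uniform. In the planted distribution, a uniformly random $k\times r$ submatrix is then overwritten with ones. The conjecture says that if $n$ and $d$ are polynomially related, $k=o(\sqrt n)$ and $r=o(\sqrt d)$, then no randomized polynomial-time algorithm distinguishes the two with error probability tending to zero.

The reduction simply takes a Gram matrix, in the spirit of Berthet and Rigollet [10].

*Proof of Theorem 3.* Take
$$d=\lceil\sqrt n\,\rceil,\qquad k=\lfloor n^{1/2-\varepsilon/3}\rfloor,\qquad r=\lfloor n^{1/4-\varepsilon/3}\rfloor,\qquad M=AA^T .$$
For every PSD matrix we have $\mathcal D_k\le\mathcal S_k\le k\lambda_k$.

In the planted case, the indicator vector of the planted rows shows that $\mathcal D_k(M)\ge k^2r$.

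In the null case, Hoeffding's inequality gives $\Pr(v^TA\xi>\tau)\le\exp(-\tau^2/2)$ for fixed unit vectors $v$ and $\xi$. The unit sphere of $\mathbb R^p$ has a $1/4$-net of size at most $9^p$, and the operator norm of a matrix is at most twice the maximum of its bilinear form over two such nets. A union bound over the $k$-row submatrices gives
$$\Pr\big(\lambda_k(M)>4\tau^2\big)\le n^k\,9^{k+d}\exp(-\tau^2/2).$$
Since $k\log n=o(\sqrt n)$, we get $\lambda_k(M)=O(\sqrt n)$ with probability tending to one.

For each of the three problems, the planted and null optima thus differ by a factor
$$\Omega(kr/\sqrt n)=\Omega(n^{1/4-2\varepsilon/3}).$$
An $n^{1/4-\varepsilon}$-approximation would distinguish the two distributions, contrary to the conjecture. $\square$

Theorem 3 concerns the worst case over $k$. We do not claim that the ratio $n^{1/4}$ is optimal for each individual $k$ between $n^{1/2}$ and $n^{3/4}$.
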